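\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\Qab{\Q^{\mathrm{ab}}}
\def\eps{\varepsilon}
\def\Ot{\widetilde O}
\def\len{\operatorname{len}}
\def\rk{\operatorname{rk}}
\def\disc{\operatorname{disc}}
\def\lc{\operatorname{lc}}
\def\aut{\operatorname{Aut}}
\def\gal{\operatorname{Gal}}

\begin{document}
\title[Factorization over $\Q$ in quadratic time]{Mahler measure, local factors and factorization over $\Q$ in almost quadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{polynomial factorization, local factor, Mahler measure, Galois group, lattice reduction}
\subjclass[2020]{Primary 11Y16; Secondary 11R06, 11R09, 11R32}

\begin{abstract}
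Let $f(x)\in\Z[x]$ have degree $n$ and coefficients of $h$ bits. We give a Las Vegas algorithm that factors $f(x)$ over $\Q$. It takes $O((nh)^{2+\eps})$ expected bit operations if the Dedekind zeta functions have a common zero-free half-plane $\operatorname{Re}s>\theta$, $\theta<1$; for instance, under GRH. The main ingredient is unconditional: an irreducible polynomial $F(x)$ of degree $n$ and Mahler measure $M(F)>1$, which is not a polynomial in $x^c$ for any $c>1$, has on average $O(n^\eps\log M(F))$ factors over $\Q_p$. Thus, apart from explicit exceptions, a polynomial with many local factors has large coefficients, and their size pays for the recombination.
\end{abstract}
\maketitle

\section{Introduction}
Let $f(x)\in\Z[x]$ be a polynomial of degree $n$, with coefficients less than $2^h$ in absolute value. Since Zassenhaus \cite{Za}, the usual way to factor $f(x)$ over $\Q$ has been to factor it over some $\Q_p$, and then to decide which local factors belong together. The local step is well understood. Gu\`ardia, Montes and Nart showed that Montes algorithm yields the Okutsu frames of the local factors and approximations of any precision, and they proposed to base global computations on these data \cite{GMN}. Faster versions followed \cite{GNP}, \cite{PW}.

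The global step dominates the worst case. Lenstra, Lenstra and Lov\'asz carried it out in polynomial time \cite{LLL}, and Sch\"onhage obtained $O((n^6+n^4h^2)^{1+\eps})$ bit operations \cite{S1}. Further progress came from van Hoeij's knapsack \cite{vH}, \cite{BHKS}, \cite{vHN}, and from faster lattice reduction \cite{NS}. We know of no published worst-case bound with an exponent of $n$ below $4$, even for bounded $h$ and under GRH.

In this paper we factor $f(x)$ by a Las Vegas algorithm with an expected number of
\begin{equation}\label{bound}
O\bigl((nh)^{1+\eps}\,(n+\min\{n,h\}^2)\bigr)
\end{equation}
bit operations (Theorem \ref{main}). This is $O((nh)^{2+\eps})$, almost quadratic in the size of the input, and it is $O(n^{2+\eps})$ for bounded coefficients. The output is always correct. The estimate of the time uses the following weak form of GRH.\medskip

\noindent{\bf Hypothesis (Z). }{\it There is a constant $\theta\in[1/2,1)$ such that no Dedekind zeta function vanishes in the half-plane $\operatorname{Re}s>\theta$.}\medskip

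As reported in \cite{FSW}, a recent preprint contributed by Cureton and Thorner, building on work of OpenAI, claims (Z) with $\theta=1-1/6000$. If that claim stands, (\ref{bound}) is unconditional. We have not checked it, so we keep (Z) as a hypothesis.

The worst-case analyses quoted above allow the number $r$ of local factors to be comparable to $n$, as it is for the Swinnerton-Dyer polynomials. We show that this is necessary only for large coefficients. There are three steps.
\begin{enumerate}
\item An irreducible polynomial $F(x)$ of degree $n$ has on average $O(n^\eps\log M(F))$ local factors, unless it is $\pm x$, cyclotomic, or a polynomial in some $x^c$ with $c>1$ (Theorem \ref{cycles}).
\item Under (Z), random primes with about $\sqrt n$ digits attain this average, up to a constant factor and an additional $\sqrt n$ (Proposition \ref{prime}).
\item The local factors can be recombined by solving one linear congruence in $O(r)$ unknowns. For $r$ about $\sqrt n+\min\{n,h\}$ the cost is (\ref{bound}) (Theorem \ref{recombine}).
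\end{enumerate}
The exceptions in (1) are removed beforehand, in Section \ref{algorithm}.

Step (1) is the heart of the paper. It combines Delsinne's theorem on the relative Lehmer problem \cite{De} with the classification of finite simple groups. The closest earlier result that we know is due to Amoroso and Masser \cite{AM}: if $\Q(\alpha)/\Q$ is Galois of degree $n$, the height of $\alpha$ is zero or $\gg n^{-\eps}$. The idea of applying Lehmer-type bounds to multiplicatively independent conjugates comes from \cite{AD} and \cite{AM}. Step (2) uses Chebotarev's theorem in the spirit of Weinberger \cite{We}, who counted the factors of $f(x)$ under GRH. Step (3) builds on \cite{BHKS} and \cite{NS}, as explained in Section \ref{recombination}.\medskip

\noindent{\bf Notation. }Logarithms are in base $2$. Implied constants may depend on $\eps$ and $\theta$, and $\Ot$ hides powers of logarithms of the parameters. We write $\lc(u)$ for the leading coefficient of $u(x)$, and $M(u)=|\lc(u)|\prod_{u(\alpha)=0}\max\{1,|\alpha|\}$. In degree $n$,
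$$M(u)\le\|u\|_1\le2^nM(u),\qquad |\disc u|\le n^nM(u)^{2n-2}.$$
We use freely the softly linear algorithms of \cite{GG} for multiplication, division, simultaneous reduction and Hensel lifting.

\section{Mahler measure and cycles in the Galois group}
For a squarefree $u(x)\in\Z[x]$, let $\nu(u)$ be the average number of cycles of an element of its Galois group, acting on the roots. This is also the average number of factors of $u(x)$ over $\Q_p$, and it is additive on coprime products. The aim of this section is to bound $\nu$. Hypothesis (Z) plays no role here.

\begin{defin}
An irreducible $F(x)\in\Z[x]$ of positive degree is \emph{ordinary} if its roots are neither zero nor roots of unity, and $F(x)\notin\Z[x^c]$ for all $c>1$.
\end{defin}

\subsection{Independent conjugates}
The next result extends theorems of Amoroso--David \cite{AD} and Amoroso--Zannier \cite{AZ}. Its original form involves the obstruction index over $\Qab$, which is at most $kD^{1/k}$.

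\begin{thm}[Delsinne \cite{De}]\label{delsinne}
Let $\alpha_1,\dots,\alpha_k$ be multiplicatively independent algebraic numbers, and $D=[\Qab(\alpha_1,\dots,\alpha_k):\Qab]$. For every $\delta>0$, the largest of their absolute logarithmic heights is at least $c(k,\delta)D^{-1/k-\delta}$, where $c(k,\delta)>0$.
\end{thm}

We fix an ordinary $F(x)$ of degree $n$, a root $\alpha$, the splitting field $E$, and the groups
$$G=\gal(E/\Q),\qquad \Gamma=\gal(E/E\cap\Qab).$$
All roots have height $\eta:=\log M(F)/n$. For a set $S$ of roots, $\rk S$ is the dimension of its span in the $\Q$-vector space $V=E^*\otimes\Q$. Theorem \ref{delsinne} gives $\eta\gg|\Gamma\alpha|^{-2}$. It also gives
\begin{equation}\label{lehmer}
\eta\gg_k D^{-1/(k-1)}
\end{equation}
whenever a subgroup of index at most $D$ in $\Gamma$ fixes $k\ge2$ independent roots.

\begin{lem}\label{inject}
The orbit $\Gamma\alpha$ maps injectively to $V$.
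\end{lem}

\begin{proof}
Suppose that $\sigma\in\Gamma$ fixes $\alpha^e$ for some $e\ge1$. Let $K=\Q(\alpha)$, let $K'$ be the subfield generated by $\alpha^e$ and the roots of unity of $K$, and let $c=[K:K']$. The norm of $\alpha$ to $K'$ is $\alpha^c$ times a root of unity of $K$. Hence $\alpha^c\in K'$, so $\alpha^c$ has degree at most $n/c$, and $F(x)\in\Z[x^c]$. Therefore $c=1$. Since $\sigma$ fixes $K'$, it fixes $\alpha$.
\end{proof}

\subsection{Three lemmas on finite groups}
The first lemma uses the random subproducts of Erd\H{o}s and R\'enyi \cite{ER}.

\begin{lem}\label{few}
Let a finite group $N$ act linearly on a $\Q$-vector space, and suppose that the orbit $Nv$ spans a space of dimension $w\ge2^j$. Then there are $\sigma_1,\dots,\sigma_j\in N$ such that $\langle\sigma_1,\dots,\sigma_j\rangle v$ spans a space of dimension at least $2^{j-1}$.
\end{lem}

\begin{proof}
On the dual of the real span of $Nv$, the mean of $\varphi(\sigma v)^2$ over $\sigma\in N$ is an invariant positive definite quadratic form in $\varphi$. For the dual inner product, the mean of $(\sigma v,z)^2$ is $(z,z)$ for every $z$. Summing over an orthonormal basis, we get $(v,v)=w$.

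Choose the $\sigma_i$ uniformly and independently. For $S\subseteq\{1,\dots,j\}$ let $\sigma_S$ be the ordered product of the $\sigma_i$ with $i\in S$. If $S\ne S'$, some $\sigma_i$ occurs exactly once in $\sigma_S^{-1}\sigma_{S'}$, so this element is uniform. The Gram matrix $A$ of the $J=2^j$ vectors $\sigma_Sv$ has trace $Jw$, and the mean of $\operatorname{tr}A^2$ is at most $Jw^2+J^2w$. Thus, for some choice,
$$\operatorname{rank}A\ge\frac{(\operatorname{tr}A)^2}{\operatorname{tr}A^2}\ge\frac1{1/J+1/w}\ge2^{j-1}.\qedhere$$
\end{proof}

For a nonabelian finite simple group $T$, let $\mu(T)$ be the least index of a proper subgroup.

\begin{lem}\label{simple}
Let $\lambda\ge2$ be an integer, and let $C$ be large enough in terms of $\lambda$. Suppose that $T$ is not alternating and $|T|>\mu(T)^C$. Then there are an integer $k$ with $\lambda\le k\le C$, and an element of $T$ of prime order greater than $k$, having at most $\mu(T)^{k/\lambda}$ conjugates under $\aut(T)$.
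\end{lem}

\begin{proof}
If $T$ is of Lie type, of rank $\rho$ over $\F_q$, then $|T|\le q^{O(\rho^2)}$, $|\operatorname{Out}(T)|\le q^{O(\rho)}$ and $\mu(T)\ge q^{c\rho}$, with absolute constants \cite[\S\S5.1--5.3]{KL}. By the classification, for large $C$ the group $T$ is classical, and the dimension $d$ of its natural module is as large as we please. Let $p$ be the characteristic.

For $3\le s\le d/2-2$, the quasisimple matrix group covering $T$ contains a copy of $\mathrm{SL}_s(\F_p)$ whose elements $y$ satisfy $\operatorname{rank}(y-1)\le2s$. In the linear case this is a diagonal block. In the other cases it acts on a pair of opposite totally singular $s$-spaces, and trivially on their orthogonal complement. This copy contains no nontrivial scalar, so it embeds in $T$. There are at most $q^{8sd}$ matrices of size $d$ and rank at most $2s$ over $\F_{q^2}$. Hence, each such $y$ has at most $\mu(T)^{c_1s}$ conjugates under $\aut(T)$, for an absolute positive integer $c_1$.

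Fix $s$, in terms of $\lambda$, so that there are fewer than $s-3$ primes up to $k:=c_1\lambda s$. By Zsigmondy's theorem, $\prod_{i=2}^s(p^i-1)$ has at least $s-3$ distinct prime divisors. So $\mathrm{SL}_s(\F_p)$ has an element of prime order greater than $k$.
\end{proof}

We denote by $\len(\sigma,\omega)$ the length of the cycle of $\sigma$ through a point $\omega$.

\begin{lem}\label{long}
Let $m$ be large in terms of the positive integer $\lambda$. Let a finite group $\overline G$ act on a set with at most $m^\lambda$ elements, and let $T_1\times\dots\times T_s$ be a normal subgroup with all $T_i\simeq A_m$. Suppose that the point $\omega$ is moved by at least one and at most $t$ of the $T_i$. Then the mean of $1/\len(\sigma,\omega)$ over $\sigma\in\overline G$ is at most $4\lambda t(\log m)/m$.
\end{lem}

\begin{proof}
Let $X_i$ be the set of the $m$ subgroups of index $m$ of $T_i$. The group $\overline G$ acts by conjugation on $\bigsqcup X_i$. The factor $T_i$ acts naturally on $X_i$ and trivially on the other $X_j$.

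The stabilizer of $\omega$ in $T_i$ has index at most $m^\lambda<\binom m{\lambda+1}$. By \cite[Thm.~5.2A]{DM}, it lies between the pointwise and the setwise stabilizers of a set $\Delta_i\subseteq X_i$ with $|\Delta_i|\le\lambda$. This set is unique, being the complement of the only orbit of size greater than $m/2$. It is empty exactly when $T_i$ fixes $\omega$. Thus, $\Delta=\bigcup\Delta_i$ is stable under the stabilizer of $\omega$ in $\overline G$, and $1\le|\Delta|\le\lambda t$. For $\xi\in\Delta$ we deduce
$$\len(\sigma,\xi)\le\lambda t\,\len(\sigma,\omega).$$

Say $\xi\in X_1$. Fix $\sigma$, let $a\ge1$ be minimal with $\sigma^aX_1=X_1$, and take $y\in T_1$ uniformly. On $X_1$ we have $(\sigma y)^a=\sigma^ay$, which is uniform in a coset of $A_m$ in $S_m$. Its cycle through $\xi$ has any given length with probability at most $2/m$. Hence the mean of $1/\len(\sigma y,\xi)$ is at most $\frac2m\sum_{i\le m}\frac1i\le4(\log m)/m$.
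\end{proof}

\subsection{The average number of cycles}

\begin{thm}\label{cycles}
For every $\eps>0$, all ordinary polynomials $F(x)$ of degree $n$ satisfy
$$\nu(F)\ll_\eps n^\eps\log M(F).$$
\end{thm}

\begin{proof}
Fix an integer $\lambda\ge2$; implied constants will depend only on $\lambda$. We show that $\nu(F)\ll n^{1+6/\lambda}\eta$. Since $\nu(F)\le n$, we are done whenever $\eta\gg n^{-6/\lambda}$.

Choose a prime $\ell\ge\lambda+2$. Take $C$ as in Lemma \ref{simple}, and such that $|A_m|\le m^C$ for $m\le\ell+6$. Take $j$ with $1+2Cj\le(2^{j-1}-1)/\lambda$, and put $n_0=3^{4^j}$. As $\eta\gg|\Gamma\alpha|^{-2}$, we may assume that $|\Gamma\alpha|>n_0$ and that $n$ is large.

Among the normal subgroups of $G$ contained in $\Gamma$ whose orbits on the roots have at most $n_0$ elements, let $Z$ be maximal. Then $Z\ne\Gamma$. Choose $Z\subset N\subseteq\Gamma$ with $N/Z$ a minimal normal subgroup of $G/Z$. All orbits of $N$ have the same size, so $|N\alpha|>n_0$. By Minkowski, a finite subgroup of $\mathrm{GL}_w(\Q)$ has order at most $3^{w^2}$. Hence Lemma \ref{inject} gives $\rk N\alpha\ge2^j$.

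Let $\mathcal B$ be the set of $Z$-orbits in $N\alpha$, and let $P$ be the transitive permutation group induced by $N$ on $\mathcal B$. It is a nontrivial quotient of $N/Z$.\medskip

\noindent{\bf Claim. }{\it Let $\sigma_1,\dots,\sigma_i\in N$ satisfy $\rk\langle\sigma_1,\dots,\sigma_i\rangle\alpha\ge k\ge2$. If the tuple of their images in $P$ has at most $I$ conjugates under $\aut(P)$, then $\eta\gg_k(nI)^{-1/(k-1)}$.}\medskip

The stabilizer $\Gamma_\alpha$ acts on $\mathcal B$ and normalizes $P$. Its subgroup centralizing the images of the $\sigma$'s has index at most $nI$ in $\Gamma$. This subgroup fixes $Z\alpha$, so it fixes the $Z$-orbit of every root in $\langle\sigma_1,\dots,\sigma_i\rangle\alpha$. A further subgroup of index at most $n_0^k$ fixes $k$ independent roots, and (\ref{lehmer}) proves the Claim.

Either $P$ is abelian, and then $|P|\le n$, or $P\simeq T^t$ with $T$ nonabelian simple. In the second case,
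\begin{equation}\label{factors}
\mu(T)\le n,\qquad\mu(T)^t\le n^2,\qquad t\le\log n.
\end{equation}
Indeed, take a minimal family of $t'$ factors with transitive product. Each of them acts nontrivially on the set of orbits of the product of the preceding ones, so it multiplies the size of the orbits by at least $\mu(T)$. Thus $\mu(T)^{t'}\le n$. The product of the other factors centralizes a transitive group, so it is semiregular and $|T|^{t-t'}\le n$. Since $\mu(T)\ge5$, we get (\ref{factors}).\medskip

\noindent{\it Case 1: $P$ is abelian, or $|T|\le\mu(T)^C$.} Then $|P|\le n^{2C}$. Lemma \ref{few} and the Claim, with $k=2^{j-1}$ and $I=n^{2Cj}$, give $\eta\gg n^{-1/\lambda}$.\medskip

In the remaining cases we use a single element $y$, of prime order $\ell'$, in one factor $T$ of $P$. After conjugation in $P$, it moves $Z\alpha$. If $\sigma\in N$ lifts $y$, then $\ell'$ divides $|\langle\sigma\rangle\alpha|$. By Lemma \ref{inject}, a power of $\sigma$ acts with order $\ell'$ on the span of this orbit, whence $\rk\langle\sigma\rangle\alpha\ge\ell'-1$. The number of conjugates of $y$ under $\aut(P)$ is $t$ times its number of conjugates under $\aut(T)$.\medskip

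\noindent{\it Case 2: $|T|>\mu(T)^C$ and $T$ is not alternating.} Take $k$ and $y$ from Lemma \ref{simple}. The Claim gives
$$\eta\gg\bigl(n^{2+k/\lambda}\bigr)^{-1/(k-1)}\ge n^{-6/\lambda}.$$

\noindent{\it Case 3: $T=A_m$ with $m>\ell+6$.} Let $y$ be an $\ell$-cycle and $k=\ell-1$. Since $m,t\le n$, the Claim gives
\begin{equation}\label{alt}
\eta\gg(nt\,m^\ell)^{-1/(\ell-2)}\ge n^{-4/\lambda}/m.
\end{equation}
If $m\le n^{1/\lambda}$ we are done. Otherwise, Lemma \ref{long} applies to $G/Z$ acting on the set of all $Z$-orbits, with normal subgroup $N/Z$ and $\omega=Z\alpha$. By transitivity, $\nu(F)$ is $n$ times the mean of $1/\len(\sigma,\alpha)$, and $\len(\sigma,\alpha)\ge\len(\sigma,Z\alpha)$. By (\ref{factors}) and (\ref{alt}),
$$\nu(F)\ll n(\log n)^2/m\ll n^{1+5/\lambda}\eta.\qedhere$$
\end{proof}

\noindent{\bf Examples. }Let $p_1,\dots,p_j$ be the first $j$ primes. The minimal polynomial of $1+\sqrt{p_1}+\dots+\sqrt{p_j}$ is ordinary, of degree $n=2^j$, with $\nu\ge n/2$ and $\log M\ll n\log\log n$. So the exponent of $\log M(F)$ in the theorem cannot be lowered.

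Polynomials in $x^c$ have to be excluded. There are arbitrarily large odd squarefree $c$ for which $(\Z/c\Z)^*$ has exponent $c^{o(1)}$ \cite{EPS}. Most affine permutations of $\Z/c\Z$ then have order $c^{o(1)}$, so that $\nu(x^c-2)=c^{1-o(1)}$.

\section{Primes with few local factors}
From now on, we say that $u(x)\in\Z[x]$ has \emph{size} $(n,L)$ if $\deg u\le n$, $\log M(u)\le L$ and $L\ge\log2n$. A prime is \emph{good} for a squarefree $u(x)$ if it does not divide $\lc(u)\disc(u)$. At most $4nL$ primes are not good.

Let $E/K$ be a Galois extension of number fields, $D_E$ the absolute discriminant of $E$, and $\mathcal C\subseteq\gal(E/K)$ a set stable under conjugation. Under (Z), the number of unramified primes of $K$ of norm at most $X$ with Frobenius in $\mathcal C$ is
\begin{equation}\label{cheb}
\frac{|\mathcal C|}{[E:K]}\operatorname{Li}(X)+O\bigl([E:K]\,X^\theta(\log X)^2\log2D_E\bigr).
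\end{equation}
For $\theta=1/2$ this is a weak form of the theorem of Lagarias and Odlyzko \cite{LO}. For general $\theta$ it follows from their explicit formula, on bounding $|X^\rho|$ by $X^\theta$ for every zero $\rho$; see also \cite{FSW}. The primes of degree greater than one are absorbed by the error term. This estimate is our only use of (Z).

The root discriminant of a compositum is at most the product of the root discriminants. Hence, if $E$ is generated by $d$ roots of a squarefree polynomial of size $(n,L)$,
\begin{equation}\label{disc}
\log D_E\le3d\,n^{d+1}L.
\end{equation}
These bounds say nothing about the whole splitting field unless the primes have about $n$ digits. But it suffices to control the short cycles, because there are few long ones.

\begin{proposition}\label{prime}
Assume {\rm(Z)}. Let $u(x)$ be squarefree of size $(n,L)$, and put $m=\lceil\sqrt n\,\rceil$, $X=(2n^mL)^{\lceil10/(1-\theta)\rceil}$. For a uniformly random good prime $p\in(X,2X]$, the expected number of irreducible factors of $u(x)$ modulo $p$ is $O(\sqrt n+\nu(u))$.
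\end{proposition}

\begin{proof}
At most $\sqrt n$ factors have degree greater than $m$. Fix $d\le m$. The Galois group $G$ of $u(x)$ acts on the $d$-tuples of distinct roots taken up to rotation. For each orbit choose a representative $(\alpha_1,\dots,\alpha_d)$. Let $E=\Q(\alpha_1,\dots,\alpha_d)$, and let $K$ be the fixed field of the stabilizer of its rotation class. Then $\gal(E/K)$ is a group of rotations.

If the rotation $\tau\colon\alpha_i\mapsto\alpha_{i+1}$ is not in $\gal(E/K)$, no member of the orbit is a cycle of an element of $G$. Otherwise $[E:K]=d$. In that case a random element of $G$ fixes on average one member of the orbit, and given that it fixes a member, it has it as a cycle with probability $1/d$. So the orbit contributes $1/d$ to $\nu(u)$.

For a good prime $p$, the cycles of Frobenius that lie in this orbit correspond to the primes of $K$ of norm $p$ with Frobenius $\tau$. By (\ref{cheb}) and (\ref{disc}), their total number for $p\le2X$ is $O(X/(d\log X))$, because $d^3n^{d+1}L\le X^{(1-\theta)/2}$. There are $\gg X/\log X$ good primes in $(X,2X]$. We conclude by summing over the orbits and over $d$.
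\end{proof}

The next lemma will detect the factors that are polynomials in $x^\ell$.

\begin{lem}\label{test}
Let $g(x)\in\Z[x]$ be irreducible of degree $d\ge1$, let $\ell$ be a prime, and suppose that $g(x^\ell)$ has size $(n,L)$. There is a randomized test, of expected cost $d(\ell d+L)(\log2nL)^{O(1)}$, that never accepts if $g(x^\ell)$ is reducible. Under {\rm(Z)}, it accepts with probability at least $1/2$ if $g(x^\ell)$ is irreducible.
\end{lem}

\begin{proof}
Let $Y=(2nL)^A$, for a large constant $A=A(\theta)$. Choose $2\ell d$ random primes $p\le Y$, reduce $g(x)$ modulo all of them simultaneously, and find its roots in each $\F_p$. Accept if some simple root is not an $\ell$-th power in $\F_p$. This has the stated cost.

Let $g(\beta)=0$ and $K=\Q(\beta)$. The polynomial $g(x^\ell)$ is irreducible if and only if $x^\ell-\beta$ is irreducible over $K$, that is, if and only if $\beta\notin K^\ell$. If the test accepts, Hensel's lemma gives an embedding $K\subset\Q_p$ with $\beta\notin\Q_p^\ell$.

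Conversely, suppose $\beta\notin K^\ell$. The splitting field $E$ of $x^\ell-\beta$ over $K$ is generated over $\Q$ by two roots of $g(x^\ell)$. The group $\gal(E/K)$ has order at most $\ell(\ell-1)$, and $\ell-1$ of its elements fix no root of $x^\ell-\beta$. At most $d$ primes of $K$ lie over each $p$. By (\ref{cheb}) and (\ref{disc}), a proportion of at least $1/(2\ell d)$ of the primes $p\le Y$ lead to acceptance.
\end{proof}

\section{Recombination of local factors}\label{recombination}
This section is unconditional. We first find the short solutions of a linear congruence, and then reduce recombination to that problem.

\subsection{Short solutions of a congruence}
Let $b_1,\dots,b_d$ be a basis of a lattice in $\Z^d$, with entries of $O(B)$ bits, where $B\ge d$. Let $x_i=\log\|b_i^*\|$ be the logarithms of the Gram--Schmidt lengths, and suppose $0\le x_i\le B$. A \emph{window} is an interval of indices, and its \emph{mean} is the mean of its $x_i$. A unimodular transformation of the vectors of a window preserves this mean and the $x_i$ outside the window. Apart from size reduction, all our transformations are composed of Gauss reductions of windows of length two. These keep the $x_i$ in $[0,B]$.

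The procedures below are recursive. A call receives only the triangular matrix of Gram--Schmidt coordinates of its window, and returns a unimodular matrix. The caller applies it, and restores the triangular size-reduced form of its own matrix.

We argue with exact real numbers, but $O(B)$ bits of precision suffice. Indeed, each of these size-reduced matrices, and its inverse, has norm $2^{O(B)}$. Hence all the unimodular matrices have entries of $O(B)$ bits. Rounding and Householder triangularization \cite[Ch.~19]{Hi} replace a matrix $A$ by $(1+\mathcal E)A$, up to an isometry, where $\|\mathcal E\|\le2^{-cB}$ for any prescribed constant $c$. For every $U$, this changes each $x_i$ of $AU$ by $O(\|\mathcal E\|)$. There are $B^{O(1)}$ roundings, so the inequalities below hold up to an error less than $2^{-B}$, for which they leave room. Thus, an update costs $\Ot(k^3B)$ to a caller whose window has length $k$.

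The recursion and the parabola in the next lemma are those of Neumaier and Stehl\'e \cite{NS}. Working at low precision is an idea of the heuristic algorithms \cite{KEF}, \cite{RH}.

\begin{lem}\label{parabola}
For every $\eps>0$ there is a constant $\kappa$ with the following property. A window of length $k$ can be transformed, in time $O(k^3B^{1+\eps})$, so that the sums $S_i$ of its first $i$ values satisfy
$$S_i\le\frac ikS_k+\kappa\,i(k-i),\qquad0\le i\le k.$$
In particular, if the window has mean $a$, its initial segments have mean at most $a+\kappa d$, and its final segments have mean at least $a-\kappa d$.
\end{lem}

\begin{proof}
For $k=2$, Gauss reduction gives $\kappa=1$ in time $\Ot(B)$ \cite{S2}. For $k>2$ put $q=\min\{k,\lceil6d^{\eps/4}\rceil\}$ and $a_l=\lfloor lk/q\rfloor$. A \emph{sweep} consists of recursive calls on the windows $(a_{l-1},a_{l+1}]$, for $0<l<q$. These windows have length at most $3k/q$, and length $2$ if $q=k$. So the depth of the recursion is $O(1/\eps)$.

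Suppose that the recursive calls achieve the constant $\kappa'$. Put
$$\varphi(i)=i(k-i),\qquad y_i=S_i-\frac ikS_k-\kappa'\varphi(i).$$
After a call on $(a,b]$, the values $y_i$ for $a<i<b$ lie below the chord joining $y_a$ and $y_b$, and the other values are unchanged. Hence, if $y\le\tau\varphi$ at $a$ and $b$, then after the call
$$y_i\le\tau\bigl(\varphi(i)-(i-a)(b-i)\bigr),\qquad a\le i\le b.$$
Now $(a_l-a_{l-1})(a_{l+1}-a_l)\ge k^2/4q^2\ge\varphi(a_l)/q^2$. So, if $y\le\tau\varphi$ at all $a_l$ before a sweep, with $\tau\ge0$, then afterwards $y\le\tau\varphi$ everywhere, and $y\le(1-q^{-2})\tau\varphi$ at all $a_l$. Initially we may take $\tau=B$. After $O(q^2\log B)$ sweeps we have $y\le\varphi$, which gives the constant $\kappa'+1$.

The cost satisfies $T(k)\ll q^3(\log B)\bigl(\Ot(k^3B)+T(k')\bigr)$, with $k'\le3k/q$. Since the depth is bounded, $T(k)=\Ot(k^3d^{3\eps/4}B)$.
\end{proof}

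\begin{lem}\label{threshold}
If $B\ge C_0\,d\log2d$, for a large constant $C_0=C_0(\eps)$, then in time $O(d^3B^{1+\eps})$ we can find a size-reduced basis and an index $0\le s\le d$ such that
$$x_i\le B/4\ \text{ for }i\le s,\qquad x_i\ge B/6\ \text{ for }i>s.$$
\end{lem}

\begin{proof}
We use Lemma \ref{parabola} with $\eps/2$. Let $w=100\lceil\log2d\rceil$ and let $j$ be a power of $2$. We claim that a window of length $wj$ and mean at least $a$ can be transformed so that each of its last $j$ values is at least
$$a-(1+\log j)(\kappa d+B/w).$$
For $j=1$ apply Lemma \ref{parabola}. For $j>1$ do the following twice: apply Lemma \ref{parabola}, apply the case $j/2$ to the final segment of length $wj/2$, and drop the last $j/2$ indices from the window. The first drop changes the mean by at most $B/w$. So both segments have mean at least $a-\kappa d-B/w$, and the claim follows. The cost is $O((wj)^3B^{1+\eps/2})$. Symmetrically, we can bound the first $j$ values from above.

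Now start with the full window. Apply Lemma \ref{parabola} to the current window, of length $k$, and suppose that its mean is at least $B/5$. If $k<w$, drop its last index. Otherwise, take the largest power $j$ of $2$ with $wj\le k$, apply the claim to the final segment of length $wj$, and drop the last $j$ indices. For large $C_0$, the dropped values are at least $B/5-B/50>B/6$. If the mean is less than $B/5$, we drop in the same way initial values that are at most $B/5+B/50<B/4$. Each round drops at least $k/2w$ indices, so the window is empty after $O(\log^22d)$ rounds.
\end{proof}

\begin{proposition}\label{knapsack}
Let $d=k+J$, let $B\ge C_0\,d\log2d$ and $2\le Q\le2^{B/2}$ be integers, and let $a_1,\dots,a_k\in[0,Q^J)$ be integers. In time $O(d^3B^{1+\eps})$ we can compute at most $d$ solutions $z\in\Z^k$ of
$$a_1z_1+\dots+a_kz_k\equiv0\pmod{Q^J},$$
with $\|z\|_\infty\le2^{B/3}$, whose $\Z$-span contains every solution with $\|z\|_\infty\le2^{B/8}$.
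\end{proposition}

\begin{proof}
Consider the following basis in $\Z^J\times\Z^k$. First take $2^B$ times the unit vectors of $\Z^J$. Then, for each $i$, take $(\lfloor2^B\{a_i/Q^j\}\rfloor)_{1\le j\le J}$ followed by the $i$-th unit vector of $\Z^k$; braces denote the fractional part. All $x_i$ are $B$ or $0$, so Lemma \ref{threshold} applies.

Write $a\cdot z=\sum a_iz_i$. Up to an error of at most $\|z\|_1$, the lattice vectors with second component $z$ have $j$-th coordinate $2^B(a\cdot z/Q^j-n_j)$, where the $n_j$ are arbitrary integers. A solution with $\|z\|_\infty\le2^{B/8}$ therefore gives a lattice vector of length less than $2^{B/6}$. Such a vector is a combination of $b_1,\dots,b_s$.

Conversely, each $b_i$ with $i\le s$ has length at most $\sqrt d\,2^{B/4}<2^{B/3}$. If $z$ is its second component, each $a\cdot z/Q^j$ is within $(d+1)2^{-2B/3}<1/Q$ of an integer. By induction on $j$, $Q^j$ divides $a\cdot z$. We output these $z$.
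\end{proof}

\subsection{Reduction to one congruence}
We fix a primitive squarefree $u(x)\in\Z[x]$ of degree $n\ge1$ and size $(n,L)$, and a good prime $p$. Let $H=\log\|u\|_1$, and let $f_1,\dots,f_r\in\Z_p[x]$ be the monic irreducible factors of $u(x)$. Following \cite{BHKS}, we attach to $e\in\Z^r$ the polynomial
$$\Phi_e=\sum_ie_i\,uf_i'/f_i\in\Z_p[x],\qquad\deg\Phi_e<n.$$
We say that $e$ is \emph{global} if $e_i=e_j$ whenever $f_i$ and $f_j$ divide the same irreducible factor $F(x)\in\Z[x]$ of $u(x)$. If $e$ is the indicator vector of the local factors of $F(x)$, then
\begin{equation}\label{true}
\Phi_e=uF'/F\in\Z[x],\qquad\|\Phi_e\|_\infty\le n2^H.
\end{equation}
Indeed, if $u=\sum u_ax^a$ and $u(\alpha)=0$, the coefficient of $x^j$ in $u/(x-\alpha)$ is
\begin{equation}\label{quot}
\sum_{a>j}u_a\alpha^{a-j-1}.
\end{equation}
This is at most $2^H$ in absolute value if $|\alpha|\le1$. For $|\alpha|>1$ it equals $-\sum_{a\le j}u_a\alpha^{a-j-1}$, and the same bound holds.

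Writing down all the $uf_i'/f_i$ to the required precision would be too expensive. We shall compress them by two random linear maps. Let $C_1=C_1(\eps)$ be a large constant, and let $B$ be the least multiple of $32$ such that
$$B\ge C_1\,(H+r\log2n+\log p+nL/r).$$
Let $Q$ be the largest power of $p$ not exceeding $2^{B/2}$, and put
$$W=2^{B/32},\qquad\rho=32r,\qquad q=Q^{400r}.$$
Then $W^\rho=2^{rB}$ and $2^{100rB}\le q\le2^{200rB}$.

We cut a polynomial $\Phi$ of degree less than $n$ into \emph{blocks}: $\Phi=\sum_bx^{b\rho}\varphi_b$, where $0\le b<n/\rho$ and $\deg\varphi_b<\rho$. For a set $S$ of indices, let $\varphi_S=\sum_{b\in S}\varphi_b$. We call $\varphi\in\Z_p[x]$ \emph{small} if $\varphi-\psi\in q\Z_p[x]$ for some $\psi\in\Q[x]$ with $\|\psi\|_\infty\le2^B$, whose coefficients have a common denominator at most $W$.

The resultant argument at the end of the next proof is adapted from \cite{BHKS}.

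\begin{lem}\label{liouville}
Let $\|e\|_\infty\le2^{B/3}$. If all the sums $\varphi_S$ of blocks of $\Phi_e$ are small, then $e$ is global.
\end{lem}

\begin{proof}
Let $\psi_S$ correspond to $\varphi_S$, with $\psi_\emptyset=0$. For $b\notin S$, the polynomial $\psi_{S\cup\{b\}}-\psi_S-\psi_b$ has denominator at most $W^3$ and coefficients at most $3\cdot2^B$. It lies in $q\Z_p[x]$, so it vanishes.

Let $t$ be the least common denominator of all $\psi_b$. A prime power exactly dividing $t$ divides the denominator of some $\psi_b$. Hence it divides the denominator of $\psi_S$ or that of $\psi_{S\cup\{b\}}$, for every $S\not\ni b$. Averaging the logarithms of the denominators over all $S$, we get $t\le W^2$. Thus, $t\Phi_e\equiv\Psi\pmod q$ for some $\Psi\in\Z[x]$ of degree less than $n$, with $\|\Psi\|_\infty\le W^22^B$.

Let $F(x)$ be an irreducible factor of $u(x)$, and let $f_i$ be one of its local factors of degree $d_i\ge\deg F/r$. The polynomial $R=\Psi-te_iu'$ satisfies $\|R\|_1\le2^{2B}$, and it is divisible by $f_i$ modulo $q$. Hence $q^{d_i}$ divides $\operatorname{Res}(F,R)$, whereas
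$$|\operatorname{Res}(F,R)|\le M(F)^n\,\|R\|_1^{\deg F}\le2^{nL+2rBd_i}<q^{d_i}.$$
So $F$ divides $R$. If $f_j$ is another local factor of $F$, evaluation at a root $\alpha$ of $f_j$ gives $t(e_j-e_i)u'(\alpha)\equiv0\pmod q$. Since $u'(\alpha)$ is a unit and $|t(e_j-e_i)|<q$, we get $e_j=e_i$.
\end{proof}

For each $b$ choose $w_b\in\Z[x]$ of degree less than $\rho$, with independent uniform coefficients in $[0,W^2)$. Define
$$\Lambda(\Phi)=\sum_bw_b\varphi_b,\qquad\deg\Lambda(\Phi)<2\rho.$$

\begin{lem}\label{hash}
Suppose that $e$ is not global and $\|e\|_\infty\le2^{B/3}$. The probability that $\Lambda(\Phi_e)\equiv y\pmod{q^2}$ for some $y\in\Z[x]$ with $\|y\|_\infty\le2^{B/3}$ is at most $3\cdot2^{-rB}$.
\end{lem}

\begin{proof}
By Lemma \ref{liouville}, some $\varphi_S$ is not small. Let $\mathcal W$ be the set of families $(w_b)$ for which the event occurs. Any polynomial of degree less than $\rho$ with integer coefficients in $[0,W)$ determines a translate of $\mathcal W$: add it to all $w_b$ with $b\in S$. These $W^\rho$ translates lie in a box with at most $(1+1/W)^{n+\rho}\le3$ times as many points as the sample space. So it suffices to show that they are disjoint.

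Otherwise, $v\varphi_S\equiv y\pmod{q^2}$ for some $v,y\in\Z[x]$ with
$$v\ne0,\quad\deg v<\rho,\quad\|v\|_\infty<W,\quad\deg y<2\rho,\quad\|y\|_\infty\le2^{B/3+1}.$$
Consider $v\psi=y$ as a linear system in the $\rho$ coefficients of $\psi$. Its matrix has rank $\rho$. The minors of order $\rho+1$ of the augmented matrix are divisible by $q^2$, and they are at most $(\rho+1)!\,W^\rho2^{B/3+1}<q$. So they vanish, and $\psi=y/v$ lies in $\Q[x]$.

By Gauss's lemma, the denominator of $\psi$ divides the content of $v$, which is less than $W$. The same lemma over $\Z_p$ gives $\varphi_S-\psi\in q\Z_p[x]$. Finally, $\|\psi\|_\infty\le2^\rho M(y)\le2^B$. Hence $\varphi_S$ is small, a contradiction.
\end{proof}

\begin{thm}\label{recombine}
Given the factorization of $u(x)$ modulo $p$, a Las Vegas algorithm factors $u(x)$ in $\Z[x]$ in expected time
$$O\bigl((n+r^2)\,(nL+rH+r^2+r\log p)^{1+\eps}\bigr).$$
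\end{thm}

\begin{proof}
Lift the $f_i$ modulo $q^3$. Choose $\Lambda$ as above, and a uniformly random linear form $\gamma$ on the polynomials of degree less than $2\rho$ over $\Z/q^3\Z$. Consider the congruence
\begin{equation}\label{congr}
\gamma\bigl(\Lambda(\Phi_e)-y\bigr)\equiv0\pmod{q^3}.
\end{equation}
Its $65r$ unknowns are the entries of $e$ and the $2\rho$ coefficients of $y$. Apply Proposition \ref{knapsack} to it, with $J=1200r$. Declare $i\sim j$ if $e_i=e_j$ in all the solutions returned.

If $e$ is the indicator vector of an irreducible factor, then $y=\Lambda(\Phi_e)$ has integer coefficients, and $\|y\|_\infty\le n^2W^22^H\le2^{B/8}$ by (\ref{true}). So $(e,y)$ lies in the span of the output. Therefore, whatever the random choices, equivalent local factors divide the same irreducible factor of $u(x)$.

Now consider all pairs $(e,y)$ with entries at most $2^{B/3}$ in absolute value. There are at most $2^{rB/2}$ vectors $e$. By Lemma \ref{hash}, with probability at least $3/4$ no pair with a non-global $e$ satisfies $\Lambda(\Phi_e)\equiv y\pmod{q^2}$. A pair that fails this congruence satisfies (\ref{congr}) with probability at most $1/q$, and there are at most $2^{65rB/2}<q/4$ pairs. So, with probability at least $1/2$, all the returned $e$ are global. The classes then correspond exactly to the irreducible factors.

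For each class, lift $\lc(u)\prod f_i$ modulo $q$ to the least absolute residues, and take the primitive part. For a correct class this is the irreducible factor up to sign, because $2^nM(u)<q/2$. Check that the product of the norms $\|\cdot\|_\infty$ of these candidates is at most $2^{n+L}$, and then that their product is $\pm u(x)$. If so, they are irreducible by the second paragraph. If not, repeat with new random choices.

It remains to compute the coefficients of (\ref{congr}). The values $l_j=\gamma(\Lambda(x^j))$, for $j<n$, are obtained by one multiplication in degree $O(\rho)$ for each block. One more multiplication gives $U(x)=\sum_{a>j}l_ju_ax^{a-j-1}$. By (\ref{quot}), the coefficient of $e_i$ in (\ref{congr}) is the sum of the values of $U$ at the roots of $f_i$. This sum is the coefficient of $x^{\deg f_i-1}$ in $Uf_i'\bmod f_i$, so a simultaneous reduction modulo all $f_i$ finishes the computation.

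The lattice step costs $O(r^3B^{1+\eps})$ and everything else costs $\Ot(nrB)$. Since $rB\ll nL+rH+r^2\log2n+r\log p$, the bound follows after renaming $\eps$.
\end{proof}

\section{Application to factorization over $\Q$}\label{algorithm}
We shall apply Theorem \ref{recombine} to divisors of the input, whose coefficients may be much larger than those of the input. The bound $H\le n+L$ is too weak for us. The following one is of a type that goes back to Mignotte \cite{Mi}.

\begin{lem}\label{norm}
If $u(x)$ is squarefree of size $(n,L)$, then $\log\|u\|_1\ll(\sqrt{nL}+L)\log2n$.
\end{lem}

\begin{proof}
We may assume that $\deg u=n$ and $L<n$. Put $t=\lceil\sqrt{nL}\,\rceil\le n$ and $N=n+t$. Let $|z|=1$, and consider the confluent Vandermonde determinant whose nodes are the roots of $u(x)$, and $z$ with multiplicity $t$. After multiplication by $|\lc(u)|^{N-1}$, Hadamard's inequality reads
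$$|\disc u|^{1/2}\,|u(z)|^t\le N^{(N+t^2)/2}M(u)^{N-1}.$$
Since $|\disc u|\ge1$ and $\|u\|_1\le(n+1)\max_{|z|=1}|u(z)|$, the lemma follows.
\end{proof}

Let $f(x)\in\Z[x]$ be primitive, with $f(0)\ne0$. For $1\le c\le n$, write
$$f(x)=\sum_{0\le j<c}x^js_{c,j}(x^c),\qquad g_c=\gcd(s_{c,0},\dots,s_{c,c-1}).$$
A polynomial $g(x)$ divides $g_c(x)$ if and only if $g(x^c)$ divides $f(x)$. In particular, $g_1=\pm f$, the polynomial $g_c$ has size $(\lfloor n/c\rfloor,L)$ with $L=\lceil h+\log2n\rceil$, and
\begin{equation}\label{descent}
g(x^\ell)\mid g_c(x)\iff g(x)\mid g_{c\ell}(x).
\end{equation}
The algorithm factors all the $g_c$, in decreasing order of $c$.\medskip

\noindent INPUT. A polynomial $f(x)\in\Z[x]$ of degree $n\ge1$, with $\|f\|_\infty<2^h$.\smallskip

\noindent OUTPUT. The irreducible factors of $f(x)$ over $\Q$, with their multiplicities.\smallskip

\noindent{\bf 1. }Divide $f(x)$ by its content and by the largest possible power of $x$, which is set aside for the output.

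\noindent{\bf 2. }For $c=n,n-1,\dots,1$, compute $g_c$ and its squarefree part $u_c$, and:

\qquad{\bf 3. }Record the cyclotomic factors of $g_c$.

\qquad{\bf 4. }For each prime $\ell\le n/c$ and each non-cyclotomic irreducible factor $g$ of $g_{c\ell}$, run the test of Lemma \ref{test} $\lceil20\log2n\rceil$ times. If it ever accepts, record $g(x^\ell)$.

\qquad{\bf 5. }Divide $u_c$ by the distinct recorded factors, and call the quotient $u$. If $u$ is constant, go to the next $c$.

\qquad{\bf 6. }Choose $\lceil20\log2n\rceil$ random good primes as in Proposition \ref{prime}, for the size $(\lfloor n/c\rfloor,L)$. Factor $u$ modulo each of them, and keep a prime with the fewest factors.

\qquad{\bf 7. }Factor $u$ by Theorem \ref{recombine}. Together with the recorded factors, this gives the irreducible factors of $g_c$.

\noindent{\bf 8. }Output the irreducible factors of $g_1$, with their multiplicities in $f(x)$.

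\begin{thm}\label{main}
The algorithm always returns the correct factorization, and it runs in expected polynomial time. Under {\rm(Z)}, for every fixed $\eps>0$ it can be run with an expected number of
$$O\bigl((nh)^{1+\eps}(n+\min\{n,h\}^2)\bigr)$$
bit operations. In particular, this number is $O((nh)^{2+\eps})$.
\end{thm}

\begin{proof}
By Lemma \ref{test} and (\ref{descent}), every recorded polynomial is an irreducible factor of $g_c$. So correctness follows from Theorem \ref{recombine}. We estimate the cost of each step, writing $N=\lfloor n/c\rfloor$. The divisors of the $s_{c,j}$ have coefficients of $O(N+L)$ bits.

\emph{Steps 1, 2 and 5.} A gcd or an exact division of such polynomials takes expected time $\Ot(N(N+L))$ \cite[Chs.~6, 9, 11]{GG}. There are $O(c)$ of them for each $c$, so the total is $\Ot(n^2L)$.

\emph{Step 3.} The $m$-th cyclotomic polynomial divides $s_{c,j}$ if and only if
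$$s_{c,j}(x)\prod_{\ell\mid m,\ \ell\text{ prime}}(x^{m/\ell}-1)\equiv0\pmod{x^m-1}.$$
Only the $m$ with $\phi(m)\le N$ matter, and they are $\Ot(N)$. Testing all $m$ and $j$ costs $\Ot(cN^2L)$, and the factors found are constructed in time $\Ot(N^2)$ \cite[\S14.10]{GG}. The total is $\Ot(n^2L)$.

\emph{Step 4.} For given $c$ and $\ell$, the degrees of the $g$ add up to at most $N/\ell$. By Lemma \ref{test}, the total cost is $\Ot(n^2+nL)$.

\emph{Step 6.} Here $\log p=O(\sqrt N\log2N+\log L)$. A random prime is found and proved prime in expected time $O((\log p)^{4+\eps})$, by interleaving the Miller--Rabin test with the algorithm of \cite{Be}. The factorization modulo $p$ takes expected time $O((N^{3/2}\log p+N\log^2p)^{1+\eps})$ \cite{KU}. The total, including the reductions modulo $p$, is $O((n^2+nL)(nL)^{O(\eps)})$.

\emph{Step 7.} Since $r\le N$, the cost is always polynomial. Assume (Z). If an irreducible factor of $g_c$ is neither ordinary nor cyclotomic, it has the form $g(x^\ell)$, with $\ell$ prime and $g$ irreducible and non-cyclotomic. By (\ref{descent}) it is tested in step 4. Hence, with probability at least $1-(2n)^{-19}$, all irreducible factors of $u$ are ordinary. As $\nu$ and $\log M$ are additive, Theorem \ref{cycles} then gives $\nu(u)\ll N^\eps L$. By Proposition \ref{prime} and Markov's inequality, with probability at least $1-(2n)^{-18}$ the chosen prime has
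$$r\ll N^\eps\bigl(\sqrt N+\min\{N,L\}\bigr)\ll N^\eps\sqrt{NL}.$$
By Lemma \ref{norm} and $r\le N$, each of $rH$, $r^2$ and $r\log p$ is then $O((NL)^{1+O(\eps)})$. So Theorem \ref{recombine} gives the cost
$$O\bigl((NL)^{1+O(\eps)}(N+\min\{N,L\}^2)\bigr).$$
In the complementary event the cost is $O((n^4L)^{1+\eps})$, which contributes a negligible amount to the expectation. Summing over $c$, we obtain $O((nL)^{1+O(\eps)}(n+\min\{n,L\}^2))$.

\emph{Step 8.} Choose a random prime of $O(\log2nL)$ bits that is good for $u_1$. The multiplicities are found by $O(n)$ divisions modulo this prime, in time $\Ot(n^2+nL)$.

Since $L=O(h+\log2n)$, the theorem follows after renaming $\eps$.
\end{proof}

The algorithm never computes a Galois group, and it does not need the constant of Theorem \ref{cycles}. Delsinne's theorem, the classification and (Z) enter only in the estimate of its running time. On the other hand, our constants are very large, and we make no claim about practical performance.

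For bounded coefficients, three costs are of order $n^2$ at the same time: the factorization modulo a prime of $\sqrt n$ digits, the lifting to a precision of $n$ digits, and the lattice reduction in dimension $\sqrt n$. All three come from the limited range of (\ref{cheb}). One expects much smaller primes to have only $n^\eps$ local factors already. A proof of this seems to lie beyond GRH, and it would be the natural first step towards the exponent $3/2$ known over finite fields.

\end{document}
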